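\documentclass[12pt,a4paper,reqno,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\mathrm{Re}\,}

\begin{document}
\title[Uniqueness for elliptic martingale problems]{On uniqueness for elliptic martingale problems --- \\ the optimal order of smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The symbol of a Markov process on $\R^d$ need not determine its law. Kallsen and Kr\"uhner proved that it does if the symbol is elliptic relative to some L\'evy exponent and has $[d/2]+3$ derivatives in the state variable. We show that H\"older smoothness of order $s$ guarantees uniqueness for all elliptic symbols if and only if $s\geq d/2$. The positive part needs neither a sector condition nor a moment condition. For every $s<d/2$, uniqueness can be destroyed by an arbitrarily small real $C^s$-perturbation of a real L\'evy exponent.
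\end{abstract}
\maketitle

\section{Introduction}
A Markov process with jumps behaves near a state $x$ like a L\'evy process, whose exponent $q(x,\cdot)$ is called the symbol. Under mild continuity assumptions a given symbol belongs to at least one process. Whether it belongs to only one is a harder question. Kallsen and Kr\"uhner \cite[Example 3.1]{kk} found an analytic symbol for which the answer is negative, so some non-degeneracy is needed. The natural condition is ellipticity: the exponents $q(x,\cdot)$ should be of comparable size for nearby $x$. We ask how smoothly an elliptic symbol must depend on $x$.

Little smoothness is needed if the symbol has additional structure. Continuous coefficients are enough in the presence of a non-degenerate diffusion part, cf.\ \cite{stroock}. H\"older continuity, or somewhat less, is enough for many jump kernels with scaling properties, cf.\ e.g.\ \cite{bt,cz,kks,ckp}. Results which compare the symbol with a general L\'evy exponent ask for much more. Hoh \cite[Chapter 5]{hoh} treats real symbols with finitely many derivatives, and B\"ottcher \cite{boettcher} treats symbols with derivatives of all orders. The closest predecessor of this paper is \cite[Theorem 4.4]{kk}. It allows for an arbitrary reference exponent and requires $[d/2]+3$ derivatives. We know of no lower order in this generality, and of no earlier lower bound.

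We prove that the optimal order is exactly $d/2$. Theorem \ref{t:counter} provides, for any $s<d/2$, an elliptic symbol of class $C^s$ for which uniqueness fails. Theorem \ref{t:main} states that uniqueness holds for all elliptic symbols of class $C^{d/2}$. Thus the optimal H\"older exponent on the line is $1/2$, and Lipschitz continuity suffices precisely in dimensions one and two.

The number $d/2$ is familiar from Bernstein's theorem: periodic functions of class $C^s$ have absolutely summable Fourier coefficients if $s>d/2$, but in general not if $s=d/2$. The idea of localising the symbol and dominating its Fourier coefficients in $x$ is taken from \cite{kk}. Related perturbation arguments for differential equations appear in \cite{chyz}. At the order $d/2$ the Fourier series diverges logarithmically, and more is needed. We use the classical devices of freezing coefficients and separating large jumps to build an approximate resolvent with logarithmic losses. These losses are then absorbed in one of two ways, depending on the growth of the symbol.

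The counterexample uses Riesz products and random sets with small Fourier coefficients, both standard tools of harmonic analysis. As in \cite[Example 3.1]{kk} and in Nadirashvili's example of a diffusion with measurable coefficients \cite{nad}, the two solutions are limits of different approximations.

Section \ref{s:symbol} collects definitions and known facts. The counterexample is constructed in Section \ref{s:counter}. The uniqueness theorem is stated in Section \ref{s:uni} and proved in Section \ref{s:proofs}. The appendix contains a lemma on trigonometric approximation.

\subsection{Notation}
We write $ux$ for the scalar product, $|x|$ for the Euclidean norm and $|x|_\infty$ for the maximum norm on $\R^d$. We set $e_u(x):=e^{iux}$. For a Schwartz function $f$ we define $\check f$ by $f(y)=\int\check f(v)e^{ivy}dv$. For a finite measure $\mu$ we set $\hat\mu(u):=\int e^{iuz}\mu(dz)$, and likewise for densities. If $s=k+\sigma$ with an integer $k\geq0$ and $\sigma\in(0,1]$, then
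$$\|f\|_{C^s(V)}:=\sum_{|\alpha|\leq k}\sup_V|\partial^\alpha f|+\sum_{|\alpha|=k}\ \sup_{x\neq y\in V}\frac{|\partial^\alpha f(x)-\partial^\alpha f(y)|}{|x-y|^\sigma}.$$
In particular, $C^1$ stands for Lipschitz continuity. We omit $V$ if $V=\R^d$. The letter $C$ denotes constants which may change from line to line. Results from \cite{kk} are numbered as in its 2016 arXiv version.

\section{The symbol and the martingale problem}\label{s:symbol}
\begin{defn}
A {\em symbol} is a measurable function $q:\R^d\times\R^d\to\mathbb C$ of the form
$$q(x,u)=iub(x)-\tfrac12uc(x)u+\int\big(e^{iuy}-1-iuy1_{\{|y|\leq1\}}\big)F(x,dy),$$
where $(b(x),c(x),F(x,\cdot))$ is a L\'evy triplet for every $x$. We call $q$ {\em bounded} if $|q(x,u)|\leq C(1+|u|^2)$ for all $x,u$. An adapted c\`adl\`ag process $X$ in $\R^d$ {\em solves the $q$-martingale problem} if
$$e_u(X(t))-\int_0^tq(X(r),u)e_u(X(r))dr$$
is a local martingale for every $u\in\R^d$. {\em Existence} holds if there is a solution for every initial law. {\em Uniqueness} holds if the law of a solution is determined by its initial law.
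\end{defn}

For bounded symbols these local martingales are martingales. The operator associated with $q$ acts on $f\in C_b^2(\R^d,\mathbb C)$ by
\begin{align*}
\A f(x):={}&\nabla f(x)b(x)+\tfrac12\mathrm{Tr}(\nabla^2f(x)c(x))\\
&+\int\big(f(x+y)-f(x)-\nabla f(x)y1_{\{|y|\leq1\}}\big)F(x,dy).
\end{align*}
It satisfies $\A e_u=q(\cdot,u)e_u$. We use the following known results.

\begin{prop}\label{p:known}
Let $q$ be a bounded continuous symbol.
\begin{enumerate}
\item Existence holds.
\item Uniqueness holds if any two solutions with the same initial law have the same one-dimensional marginals.
\item Suppose that uniqueness holds for $q$ and that a symbol $q'$ agrees with $q$ on $U\times\R^d$, where $U$ is open. Stop a solution $X$ for $q'$ as soon as $X(t)$ or $X(t-)$ is outside $U$. The law of the stopped process is determined by its initial law.
\item Suppose that every point has a neighbourhood on which $q$ agrees with a bounded continuous symbol for which uniqueness holds. Then uniqueness holds for $q$.
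\end{enumerate}
\end{prop}
\begin{proof}
Statement (1) is \cite[Theorem 3.15]{hoh}. One passes from compactly supported test functions to $e_u$ by cutting off and dominated convergence. For (2)--(4) see \cite[Theorems 4.4.2, 4.6.1, 4.6.2]{ek}.
\end{proof}

The next inequality is standard as well.
\begin{lem}\label{l:levy}
Any L\'evy exponent $\psi$ satisfies
$$|\psi(u+v)-\psi(u)-\psi(v)|\leq2\sqrt{|\psi(u)||\psi(v)|},\quad u,v\in\R^d.$$
In particular, the even function $|\psi|^{1/2}$ is subadditive, and
$$H(R):=1+\sup_{|u|\leq R}|\psi(u)|$$
satisfies $H(tR)\leq(1+t)^2H(R)$ for $t,R\geq0$.
\end{lem}
\begin{proof}
The difference on the left equals $-ucv+\int(e^{iuy}-1)(e^{ivy}-1)F(dy)$. Apply the Cauchy--Schwarz inequality and $ucu+\int|e^{iuy}-1|^2F(dy)=2|\Re\psi(u)|$.
\end{proof}

We combine ellipticity and smoothness in one condition.
\begin{defn}\label{d:elliptic}
Let $s>0$. A symbol $q$ is {\em $C^s$-elliptic} if for every $x_0\in\R^d$ there are an open ball $V$ centred at $x_0$ and a constant $C$ such that
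$$\|q(\cdot,u)\|_{C^s(V)}\leq C\big(1+|q(x_0,u)|\big),\quad u\in\R^d.$$
\end{defn}
Such a symbol is continuous, and it is $C^{s'}$-elliptic for all $s'\in(0,s)$.

\section{Counterexamples}\label{s:counter}
\begin{thm}[Non-uniqueness]\label{t:counter}
Let $0<s<d/2$ and $\gamma\in(0,1)$. There are a real L\'evy exponent $\psi$ and a real bounded continuous symbol $q$ with
\begin{equation}\label{e:close}
\|q(\cdot,u)-\psi(u)\|_{C^s}\leq\gamma\min\{1,|\psi(u)|\},\quad u\in\R^d,
\end{equation}
such that the $q$-martingale problem has two solutions with different laws which start in the same point. The symbol has $b=0$, $c=0$ and jumps of size at most one.
\end{thm}

By \eqref{e:close}, $q$ is $C^s$-elliptic. The idea is to use sparse random sets $D_l$ which live on finer and finer scales. Outside these sets the process moves like a L\'evy process, which is unlikely to hit them. From $D_{l+1}$, however, it is steered into $D_l$. This is hardly visible in the symbol because random sets have small Fourier coefficients. One solution avoids all the sets, while the other descends through them from $l=\infty$.

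\begin{proof}
{\em Step 1: Parameters.}
By increasing $s$ we may assume that it is not an integer. Choose an integer $n>s$ and $\eps\in(0,1/2)$ such that
$$2\beta:=(d/2-d\eps)(1-s/n)-(1+\eps)s>0,$$
and then $m\in\N$ with $(1+\eps)^{1-m}\leq\eps$. For $k,l\geq1$ set
$$K_l:=\lceil\exp((1+\eps)^l)\rceil,\qquad p_l:=16^{-l},\qquad\delta_k:=1/K_{m(k-1)+1}.$$
Then $K_{l+1}\leq2K_l^{1+\eps}$, and $\delta_k\geq K_l^{-\eps}/2$ for $l\geq mk$. We only consider $k$ so large that $\sqrt d\,\delta_k\leq1/8$, that $K_l\delta_k\geq2$ for $l\geq mk$, and that
\begin{equation}\label{e:small}
\sum_{j>k}8^j\delta_j\leq1/K_{mk}.
\end{equation}
Factors bounded by $C^{l^2}$ are written as $K_l^{o(1)}$.

For $l\geq1$ and $c\in\Z^d$ let $\xi_{l,c}\in\{0,1\}$ be random variables with mean $p_l$. They are taken to be $K_l\Z^d$-periodic in $c$ and otherwise independent. Let $\varphi\in C_c^\infty((-1,1)^d)$ be nonnegative with $\sum_c\varphi(\cdot-c)=1$. Define
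\begin{align*}
G_l(x)&:=p_l^{-1}\sum_c\xi_{l,c}\,\varphi(K_lx-c),\\
D_l(r)&:=\{x:|K_lx-c|_\infty\leq r\text{ for some $c$ with }\xi_{l,c}=1\},\\
g_l(x,z)&:=G_l(x+z)G_l(x-z)-1.
\end{align*}
These objects are $\Z^d$-periodic in $x$, and $G_l$ vanishes outside the closed set $D_l(1)$. Let $\rho$ be a smooth even probability density supported in $\{1/2\leq|z|_\infty\leq1\}$, and let $\rho_k:=\delta_k^{-d}\rho(\cdot/\delta_k)$. For a finite non-empty set $S\subset\{mk,mk+1,\dots\}$ put
$$I_{k,S}(x,u):=\int e^{iuz}\prod_{j\in S}g_j(x,z)\,\rho_k(z)dz.$$
This is real because $g_j$ and $\rho_k$ are even in $z$.

{\em Step 2: Choice of the sets.}
We claim that there is a realisation of the $\xi_{l,c}$ such that, for all large $k$, all $l\geq mk$ and all $S$ as above with $\max S=l$,
\begin{equation}\label{e:flat}
\sup_{x,u}|I_{k,S}(x,u)|\leq K_l^{-d/2+d\eps},\qquad\mathrm{Leb}\big(D_l(4)\cap[0,1]^d\big)\leq l^2p_l.
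\end{equation}

Fix $k,S,x,u$ and condition on all $\xi_{j,c}$ with $j<l$. For $z$ in the support of $\rho_k$, the variables $G_l(x+z)$ and $G_l(x-z)$ involve different $\xi_{l,c}$. They are therefore independent with mean one, and $I_{k,S}(x,u)$ has conditional mean zero. It depends on at most $C(K_l\delta_k)^d$ of the $\xi_{l,c}$. Changing one of them affects the integrand only on a set of measure $CK_l^{-d}$. Since $|g_j|\leq p_j^{-2}$, the integral changes by at most $K_l^{o(1)}(K_l\delta_k)^{-d}$.

The bounded differences inequality \cite{mcd} states that $P(|Y-EY|>t)\leq2\exp(-2t^2/\sum_i c_i^2)$ if $Y$ is a function of independent variables and changing the $i$-th variable changes $Y$ by at most $c_i$. We obtain
$$P\big(|I_{k,S}(x,u)|>\tfrac12K_l^{-d/2+d\eps}\big)\leq2\exp\big(-K_l^{d\eps-o(1)}\big).$$
The function $I_{k,S}$ is Lipschitz in $(x,u)$ with constant $K_l^{1+o(1)}$. Integration by parts gives $|I_{k,S}(x,u)|\leq K_l^{1+o(1)}/|u|$. It is therefore enough to control $I_{k,S}$ on a net of mesh $K_l^{-d-2}$ in $[0,1]^d\times\{|u|\leq K_l^{d+2}\}$. The net has at most $K_l^C$ points, and there are at most $l2^l$ pairs $(k,S)$ for given $l$. By the Borel--Cantelli lemma, the first inequality in \eqref{e:flat} holds almost surely for all large $l$.

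The Lebesgue measure in \eqref{e:flat} has mean at most $8^dp_l$. Markov's inequality and the Borel--Cantelli lemma yield the second inequality for large $l$. This proves the claim, and we fix such a realisation from now on.

{\em Step 3: The jump laws.}
By mollifying the indicator of $D_l(5/2)$ we get smooth functions $\theta_l$ with $1_{D_l(2)}\leq\theta_l\leq1_{D_l(3)}$ and $|\partial^\alpha\theta_l|\leq C_\alpha K_l^{|\alpha|}$. Let $h_l:=1-(1-\theta_l)(1-\theta_{l+1})$, which takes values in $[0,1]$. Consider the nonnegative symmetric measures
$$\nu_{k,N}(x,dz):=\prod_{l=mk}^N\big(1+h_l(x)g_l(x,z)\big)\rho_k(z)dz.$$
Expanding the product gives
$$\hat\nu_{k,N}(x,u)=\hat\rho_k(u)+\sum_{\emptyset\neq S\subset\{mk,\dots,N\}}I_{k,S}(x,u)\prod_{j\in S}h_j(x).$$
A summand with $\max S=l$ is bounded by $K_l^{-d/2+d\eps}$. Its $x$-derivatives up to order $n$ are bounded by $K_l^{(1+\eps)n+o(1)}$, uniformly in $u$. By the interpolation inequality
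$$\|f\|_{C^s}\leq C\|f\|_\infty^{1-s/n}\max_{|\alpha|\leq n}\|\partial^\alpha f\|_\infty^{s/n},$$
its $C^s$-norm is at most $K_l^{-2\beta+o(1)}$. For large $k$ these bounds add up to at most $K_{mk}^{-\beta}$.

Hence $\nu_{k,N}(x,\cdot)$ converges weakly as $N\to\infty$, and the total mass of the limit differs from $1$ by at most $K_{mk}^{-\beta}$ in $C^s$. Dividing by this mass, we obtain symmetric probability measures $\kappa_k(x,\cdot)$ on $\{|z|_\infty\leq\delta_k\}$. Since $C^s$ is a Banach algebra, $R_k(x,u):=\hat\kappa_k(x,u)-\hat\rho_k(u)$ satisfies
$$\|R_k(\cdot,u)\|_{C^s}\leq CK_{mk}^{-\beta},\quad u\in\R^d.$$
The construction also gives the following two properties.
\begin{enumerate}
\item[(a)] If $l\geq mk$ and $x\in D_l(2)\cup D_{l+1}(2)$, then $x+z\in D_l(1)$ for $\kappa_k(x,\cdot)$-almost all $z$. Indeed, the $l$-th factor equals $G_l(x+z)G_l(x-z)$ in this case.
\item[(b)] If $x\notin\bigcup_{l\geq mk}D_l(3)$, then $\kappa_k(x,dz)=\rho_k(z)dz$.
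\end{enumerate}

{\em Step 4: The symbol.}
Let $\omega$ be an even Schwartz function with $\hat\omega=1$ on $[-1,1]^d$, and let $\omega_k:=\delta_k^d\omega(\delta_k\cdot)$. The function $R_k(x,\cdot)$ is even, vanishes at $0$ and is reproduced by convolution with $\omega_k$. Therefore
$$R_k(x,u)=\frac12\int R_k(x,v)\big(\omega_k(v+u)+\omega_k(v-u)-2\omega_k(v)\big)dv.$$
The second difference has $L^1$-norm at most $C\min\{1,\delta_k^2|u|^2\}$, and this is at most $C(1-\hat\rho_k(u))$. It follows that
\begin{equation}\label{e:Rk}
\|R_k(\cdot,u)\|_{C^s}\leq CK_{mk}^{-\beta}(1-\hat\rho_k(u)).
\end{equation}
For a large integer $k_0$ define
$$q_N(x,u):=\sum_{k=k_0}^N2^k(\hat\kappa_k(x,u)-1),\qquad\psi(u):=\sum_{k=k_0}^\infty2^k(\hat\rho_k(u)-1).$$
We have $|\hat\kappa_k(x,u)-1|\leq\sqrt d\,\delta_k|u|$ and $\sum_k2^k\delta_k<\infty$. Hence $q_N$ converges, uniformly in $x$ and locally uniformly in $u$, to a real bounded continuous symbol $q$. By \eqref{e:Rk}, inequality \eqref{e:close} holds if $k_0$ is large enough.

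Let $\Pi_k$, $k\geq k_0$, be independent Poisson processes with rates $2^k$. Consider the process which, at each point of $\Pi_k$ with $k\leq N$, makes a jump with law $\kappa_k(x,\cdot)$, where $x$ is its current position. We call this a jump of type $k$. The process solves the $q_N$-martingale problem. Its increments are dominated by those of the subordinator $\sqrt d\sum_k\delta_k\Pi_k$. If the starting points converge as $N\to\infty$, the laws are thus tight by Aldous' criterion. Every limit point solves the $q$-martingale problem by \cite[Lemma 4.5.1]{ek}.

The functional
$$\Theta(X):=\int_1^2\theta_{mk_0}(X(t))dt$$
is bounded and continuous on the Skorokhod space. It suffices to find $x_0$ and points $x_N\to x_0$ with the following property: the $N$-th process satisfies $E\Theta\leq1/4$ if it starts in $x_0$, and $E\Theta\geq3/4$ if it starts in $x_N$.

Let $\Omega_0$ be the event that $\Pi_k$ has at most $8^k$ points in $[0,2]$ for all $k\geq k_0$. For large $k_0$ we have $P(\Omega_0)\geq7/8$. By \eqref{e:small},
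\begin{enumerate}
\item[(c)] on $\Omega_0$, the maximum norms of all jumps of types $>k$ in $[0,2]$ add up to at most $1/K_{mk}$.
\end{enumerate}

{\em Step 5: A solution which avoids the sets.}
Let $Z_N$ be the compound Poisson process which jumps with law $\rho_k$ at the points of $\Pi_k$, $k_0\leq k\leq N$. We use the same jumps for all $N$, so that (c) applies. Let $l\geq mk_0$ and $k:=\lceil l/m\rceil$. On $\Omega_0$, each $Z_N(t)$ with $t\leq2$ has maximum distance at most $1/K_l$ from the set
$$\{Z_j(t):k_0\leq j\leq k,\ t\leq2\},$$
which has at most $l8^{l+1}$ elements. Consider the set of $x\in[0,1]^d$ such that $x+Z_N(t)\in D_l(3)$ for some $N$ and some $t\leq2$. By \eqref{e:flat} and periodicity, its measure on $\Omega_0$ is at most $l8^{l+1}l^2p_l=8l^32^{-l}$.

For large $k_0$ the sum of these bounds over $l\geq mk_0$ is at most $1/8$. Fubini's theorem yields a point $x_0$ such that, with probability at least $3/4$, no $x_0+Z_N$ visits $\bigcup_{l\geq mk_0}D_l(3)$ during $[0,2]$. By (b), the $N$-th process started in $x_0$ can be realised so as to agree with $x_0+Z_N$ until such a visit. Hence $E\Theta\leq1/4$.

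{\em Step 6: A solution which descends through the sets.}
By \eqref{e:flat} we have $I_{N,\{mN\}}(x_0,0)>-1$. Hence there is $x_N\in D_{mN}(1)$ with $|x_N-x_0|_\infty\leq\delta_N$. Let $X$ be the $N$-th process started in $x_N$. We argue on $\Omega_0$ and on the time interval $[0,2]$.

First, once $X$ has visited $D_{mk}(1)$, it stays in $D_{mk}(2)$. Indeed, by (c) it cannot leave $D_{mk}(2)$ before the next jump of type $\leq k$, and by (a) this jump takes it back to $D_{mk}(1)$.

Set $T_N:=0$. For $k_0\leq k<N$ list the points of $\Pi_{k_0},\dots,\Pi_{k+1}$ after $T_{k+1}$ in increasing order. Let $T_k$ be the first time at which $m$ consecutive points of this list have all been of type $\leq k$. We claim that $X(T_k)\in D_{mk}(1)$ if $T_k\leq2$.

This is clear for $k=N$. Suppose that it holds for $k+1$, and let $t_1<\dots<t_m=T_k$ be the $m$ points. The first observation gives $X(t_1-)\in D_{m(k+1)}(2)$, so $X(t_1)\in D_{m(k+1)-1}(1)$ by (a). Between $t_i$ and $t_{i+1}$ there are only jumps of types $>k+1$. Repeated use of (c) and (a) gives $X(t_i)\in D_{m(k+1)-i}(1)$ for $i=1,\dots,m$, which proves the claim.

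The points in the list arrive at rate at least $2^{k+1}$. Independently of each other and of the arrival times, they are of type $\leq k$ with probability at least $1/3$. Grouping them into blocks of length $m$, we get $E(T_k-T_{k+1})\leq m3^m2^{-k-1}$. Thus $ET_{k_0}\leq m3^m2^{-k_0}\leq1/8$ for large $k_0$. On $\Omega_0\cap\{T_{k_0}\leq1\}$ the process lies in $D_{mk_0}(2)$ throughout $[1,2]$. Hence $E\Theta\geq3/4$.
\end{proof}

\section{The uniqueness theorem}\label{s:uni}
The range of exponents in Theorem \ref{t:counter} cannot be enlarged, not even by its endpoint.

\begin{thm}[Uniqueness]\label{t:main}
If $q$ is a $C^{d/2}$-elliptic symbol, then uniqueness holds for the $q$-martingale problem. If $q$ is also bounded, then existence holds as well.
\end{thm}
The proof occupies Section \ref{s:proofs}. Together with Theorem \ref{t:counter} it yields the following characterisation.

\begin{cor}
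Let $d\in\N$ and $s>0$. Uniqueness holds for all $C^s$-elliptic symbols on $\R^d$ if and only if $s\geq d/2$.
\end{cor}

We compare this with \cite[Theorem 4.4]{kk}. There it is assumed that
\begin{equation}\label{e:kk}
|\Re q(x,u)|\geq g_1(x)|\phi(u)|,\qquad|\partial_x^\alpha q(x,u)|\leq g_2(x)|\phi(u)|,\quad|\alpha|\leq[d/2]+3,
\end{equation}
for a L\'evy exponent $\phi$ and bounded positive functions $g_1,g_2$. In addition, $b$, $c$ and $\int|y|^2F(\cdot,dy)$ are assumed to be bounded. Condition \eqref{e:kk} implies $C^{d/2}$-ellipticity, and it still does so if $[d/2]+3$ is replaced by $\lceil d/2\rceil$. No smaller integer works. Indeed, take an integer $k<d/2$ and $s\in(k,d/2)$. The symbol in Theorem \ref{t:counter} then satisfies the moment condition, and it satisfies \eqref{e:kk} for $|\alpha|\leq k$ with $\phi=\psi$.

Moreover, \eqref{e:kk} contains the sector condition $|q(x,u)|\leq C_x|\Re q(x,u)|$. Definition \ref{d:elliptic} does not, so the imaginary part of the symbol may dominate.

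\begin{rem}
\begin{enumerate}
\item Suppose that $q$ in Theorem \ref{t:main} is bounded and that $\A$ maps $C_c^\infty(\R^d)$ to functions vanishing at infinity. Then the solution is a Feller process by \cite[Theorem 1.1]{kuehn}.
\item The order $d/2$ is optimal for the class of all elliptic symbols. For special classes, such as those in \cite{stroock,bt,cz,kks,ckp}, less is needed, and Theorem \ref{t:main} does not contain these results.
\end{enumerate}
\end{rem}

\section{Proofs}\label{s:proofs}
\subsection{Reduction to periodic symbols}
We will prove the following special case.
\begin{prop}\label{p:periodic}
Let $q$ be a symbol which is $2\pi\Z^d$-periodic in $x$. Suppose that for some L\'evy exponent $\psi$ and all $x,u\in\R^d$
\begin{equation}\label{e:P}
\|q(\cdot,u)\|_{C^{d/2}}\leq C(1+|\psi(u)|),\qquad1+|\psi(u)|\leq C(1+|q(x,u)|).
\end{equation}
Then uniqueness holds for the $q$-martingale problem.
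\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main}, given Proposition \ref{p:periodic}]
Fix $x_0$ and set $\psi:=q(x_0,\cdot)$. On the ball $V$ from Definition \ref{d:elliptic} we have
$$|q(x,u)-\psi(u)|\leq C|x-x_0|^{1/2}(1+|\psi(u)|).$$
After shrinking $V$, the second inequality in \eqref{e:P} holds for $x\in V$. Choose a smooth $2\pi\Z^d$-periodic map $\Phi:\R^d\to V$ which is the identity near $x_0$. The symbol $q(\Phi(x),u)$ is bounded and continuous, satisfies \eqref{e:P} and agrees with $q$ near $x_0$. If $q$ is bounded, the theorem now follows from Proposition \ref{p:known}(1),(4).

In general, let $\Phi_n$ be a smooth map with bounded range which is the identity on $\{|x|<n\}$. The symbol $q(\Phi_n(x),u)$ is bounded and $C^{d/2}$-elliptic. By Proposition \ref{p:known}(3), the law of a solution for $q$ is determined up to its exit from this ball. The exit times tend to infinity because the paths are c\`adl\`ag.
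\end{proof}

\subsection{An approximate resolvent}
From now on $q$ and $\psi$ are as in Proposition \ref{p:periodic}, and $H$ is as in Lemma \ref{l:levy}. Constants $C$ depend only on $d$, $q$ and $\psi$. Fix $u_0\in\R^d$ and let $\Gamma:=u_0+\Z^d$. Denote by $\T$ the space of finite sums $f=\sum_{u\in\Gamma}f[u]e_u$. Given $\lambda>0$, we set $w(u):=\lambda+|\psi(u)|$ and
$$\deg f:=\max\{|u|:f[u]\neq0\},\qquad\|f\|_A:=\sum_u|f[u]|,\qquad\|f\|_w:=\sum_uw(u)|f[u]|.$$

\begin{prop}\label{p:res}
There is a constant $a\geq1$ with the following property. Let $K\geq a$, $L:=\log K$, $\lambda\geq aH(L^3)$ and $N\in\N$. Then for any $f\in\T$ there is $g\in\T$ such that
\begin{enumerate}
\item $\deg g\leq\deg f+NKL^a$,
\item $\|g\|_w\leq L^{aN}\|f\|_A$,
\item $\|(\lambda-\A)g-f\|_\infty\leq\big(L^{aN}K^{-d/2}+(aH(L^3)/\lambda)^N\big)\|f\|_A$.
\end{enumerate}
\end{prop}

The proof treats small and large jumps separately. Put
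$$\delta:=1/\lceil L^3\rceil,\qquad M:=H(L^3).$$
Throughout this subsection, $K$ and $\lambda/M$ are assumed to exceed a sufficiently large constant. Lemma \ref{l:levy} gives
\begin{equation}\label{e:weight}
1+|\psi(v/\delta)|\leq C(1+|v|)^2M,\qquad w(u+v/\delta)\leq C(1+|v|)^2w(u).
\end{equation}
Let $\chi\in C_c^\infty((-\pi/4,\pi/4)^d)$ take values in $[0,1]$ and equal $1$ near $0$. Define
$$\A_0f(x):=\A\big(\chi((\cdot-x)/\delta)f\big)(x),\qquad\B:=\A-\A_0.$$
Then $\A_0f(x)$ depends only on the values of $f$ on $x+\delta(-\pi/4,\pi/4)^d$. Moreover, $\A_0e_u=q_0(\cdot,u)e_u$ with
$$q_0(x,u):=\int\check\chi(v)q(x,u+v/\delta)dv.$$
The operator
$$\B f(x)=\int(1-\chi(y/\delta))f(x+y)F(x,dy)$$
is positive, and $\B1=-q_0(\cdot,0)\leq CM$ by \eqref{e:P} and \eqref{e:weight}. Consequently,
\begin{equation}\label{e:split}
\|\B f\|_\infty\leq CM\|f\|_\infty,\qquad|q-q_0|\leq CM,\qquad\|q_0(\cdot,u)\|_{C^{d/2}}\leq Cw(u).
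\end{equation}

\begin{lem}[Maximum principle]\label{l:max}
For $f\in\T$ we have $\lambda\|f\|_\infty\leq\|(\lambda-\A)f\|_\infty$ and $\lambda\|f\|_\infty\leq\|(\lambda-\A_0)f\|_\infty$.
\end{lem}
\begin{proof}
Since $|f|$ is periodic, it attains its maximum at some point $x$. We may assume that $f(x)=\|f\|_\infty$. Then both $\Re f$ and $\chi((\cdot-x)/\delta)\Re f$ have a global maximum at $x$. Hence $\Re\A f(x)\leq0$ and $\Re\A_0f(x)\leq0$.
\end{proof}

\begin{lem}[Small jumps]\label{l:small}
For any $f\in\T$ there is $g\in\T$ with $\deg g\leq\deg f+KL^5$ and
$$\|g\|_w\leq L^{3d+1}\|f\|_A,\qquad\|(\lambda-\A_0)g-f\|_\infty\leq L^{3d+1}K^{-d/2}\|f\|_A.$$
\end{lem}
\begin{proof}
{\em Step 1: Freezing the coefficients.}
Choose a nonnegative $\eta\in C_c^\infty((-\pi/4,\pi/4)^d)$ whose translates by $\frac\pi4\Z^d$ add up to one. Let $Z$ be the lattice $\frac{\pi\delta}4\Z^d$ modulo $2\pi\Z^d$, which has $(8/\delta)^d$ points. For $z\in Z$ let $\eta_z$ be the $2\pi\Z^d$-periodisation of $\eta((\cdot-z)/\delta)$. Then $\sum_{z\in Z}\eta_z=1$.

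Fix $z\in Z$ and $u\in\Gamma$. The function $(\A_0-q_0(z,u))(\eta_ze_u)$ is the product of $e_u$ and a periodic function. The latter vanishes outside $z+\delta(-\pi/2,\pi/2)^d+2\pi\Z^d$. At $z+\delta y$, $y\in[-\pi,\pi]^d$, it equals $p_1(y)+p_2(y)$, where
\begin{align*}
p_1(y)&:=\int\check\eta(v)e^{ivy}\big(q_0(z+\delta y,u+v/\delta)-q_0(z,u+v/\delta)\big)dv,\\
p_2(y)&:=\int\check\eta(v)e^{ivy}\big(q_0(z,u+v/\delta)-q_0(z,u)\big)dv.
\end{align*}
The operator with frozen symbol $q_0(z,\cdot)$ has the same range of dependence as $\A_0$. Hence $p_2$, and therefore also $p_1$, vanishes outside $(-\pi/2,\pi/2)^d$. We extend both functions $2\pi\Z^d$-periodically.

Since $d/2\geq1/2$, any function $h$ satisfies
$$\|h(z+\delta\cdot)-h(z)\|_{C^{d/2}((-\pi,\pi)^d)}\leq C\delta^{1/2}\|h\|_{C^{d/2}}.$$
By \eqref{e:split}, \eqref{e:weight} and the rapid decay of $\check\eta$, we get
$$\|p_1\|_{C^{d/2}}\leq C\delta^{1/2}w(u).$$
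Lemma \ref{l:levy} for $q(z,\cdot)$, together with \eqref{e:P}, \eqref{e:weight} and \eqref{e:split}, yields
\begin{align*}
|q_0(z,u+v/\delta)-q_0(z,u)|&\leq|q(z,v/\delta)|+2\sqrt{|q(z,u)||q(z,v/\delta)|}+CM\\
&\leq C(1+|v|)^2(M/\lambda)^{1/2}w(u).
\end{align*}
Therefore $\|p_2\|_{C^{d/2+1}}\leq C(M/\lambda)^{1/2}w(u)$. By Lemma \ref{l:bernstein} there are coefficients $c_k$, $k\in\Z^d$, $|k|\leq K$, such that
\begin{equation}\label{e:ck}
\begin{split}
\Big\|p_1+p_2-\sum_kc_ke_k\Big\|_\infty&\leq CK^{-d/2}w(u),\\
\sum_k|c_k|&\leq C\big(L\delta^{1/2}+(M/\lambda)^{1/2}\big)w(u).
\end{split}
\end{equation}
Note that $L\delta^{1/2}\leq L^{-1/2}$ is small.

{\em Step 2: One step of the iteration.}
Consider the $5^d$ points $z'=z+\frac{\pi\delta}4j$ with $j\in\Z^d$, $|j|_\infty\leq2$. Modulo $2\pi\Z^d$, the sum of the corresponding $\eta_{z'}$ equals $1$ on $z+\delta[-\pi/2,\pi/2]^d$ and vanishes outside $z+\delta(-\pi,\pi)^d$. We multiply the approximation \eqref{e:ck} by this sum. For $x=z+\delta y$ we have $e_k(y)e_u(x)=e^{-ikz/\delta}e_{u+k/\delta}(x)$, and $u+k/\delta\in\Gamma$ because $1/\delta$ is an integer.

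Since $\Re q\leq0$, inequalities \eqref{e:P} and \eqref{e:split} imply
$$|\lambda-q_0(z,u)|\geq\tfrac12(\lambda+|q(z,u)|)-CM\geq w(u)/C.$$
Dividing by $\lambda-q_0(z,u)$, we arrive at
\begin{equation}\label{e:step}
\eta_ze_u=(\lambda-\A_0)\frac{\eta_ze_u}{\lambda-q_0(z,u)}+\sum_{z'\in Z}\ \sum_{u'\in\Gamma,\ |u'-u|\leq K/\delta}c(z',u')\eta_{z'}e_{u'}+r.
\end{equation}
Here $\|r\|_\infty\leq CK^{-d/2}$, and $\sum|c(z',u')|\leq1/2$ because $K$ and $\lambda/M$ are large.

{\em Step 3: Iteration.}
Write $f=\sum_{z,u}f[u]\eta_ze_u$. The moduli of these coefficients add up to $(8/\delta)^d\|f\|_A$. Apply \eqref{e:step} to each term, then to each term in the resulting sum, and so on, $J:=\lceil dL\rceil$ times. Since $2^{-J}\leq K^{-d/2}$, we obtain a finite sum $\tilde g=\sum\alpha(z,u)\eta_ze_u$ over $z\in Z$ and $u\in\Gamma$ with $|u|\leq\deg f+JK/\delta$, such that
$$\sum|\alpha(z,u)|w(u)\leq C\delta^{-d}\|f\|_A,\qquad\|(\lambda-\A_0)\tilde g-f\|_\infty\leq C\delta^{-d}K^{-d/2}\|f\|_A.$$
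The $k$-th Fourier coefficient of $\eta_z$ has modulus $\delta^d|\check\eta(\delta k)|$. By \eqref{e:weight},
$$\sum_{k\in\Z^d}\delta^d|\check\eta(\delta k)|w(u+k)\leq Cw(u),$$
and the terms with $|k|>K/\delta$ contribute at most $CK^{-d/2}w(u)$. Define $g$ by dropping these terms from the Fourier series of each $\eta_z$ in $\tilde g$. We have $\|(\lambda-\A_0)e_{u+k}\|_\infty\leq Cw(u+k)$ and $1/\delta\leq2L^3$. Hence $g$ has the required properties for large $K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:res}]
Let $f_0:=f$. Given $f_j\in\T$, Lemma \ref{l:small} provides $g_j\in\T$ and a remainder $r_j$ with
$$(\lambda-\A_0)g_j=f_j+r_j.$$
We have $\B g_j=\sum_ug_j[u](q-q_0)(\cdot,u)e_u$ and $\|(q-q_0)(\cdot,u)\|_{C^{d/2}}\leq Cw(u)$. Lemma \ref{l:bernstein} yields a decomposition $\B g_j=f_{j+1}+r_j'$ with $f_{j+1}\in\T$ and
$$\deg f_{j+1}\leq\deg g_j+K,\qquad\|f_{j+1}\|_A\leq CL\|g_j\|_w,\qquad\|r_j'\|_\infty\leq CK^{-d/2}\|g_j\|_w.$$
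With $a_0:=3d+3$, induction shows that
\begin{gather*}
\|f_j\|_A\leq L^{a_0j}\|f\|_A,\qquad\|g_j\|_w\leq L^{a_0(j+1)}\|f\|_A,\\
\|r_j\|_\infty+\|r_j'\|_\infty\leq L^{a_0(j+1)}K^{-d/2}\|f\|_A.
\end{gather*}
The supremum norm behaves much better than $\|\cdot\|_A$. Indeed, we may assume $CM\leq\lambda$, and Lemma \ref{l:max} and \eqref{e:split} give
$$\|f_{j+1}\|_\infty\leq\frac{CM}\lambda\|f_j\|_\infty+\|r_j\|_\infty+\|r_j'\|_\infty.$$
The function $g:=\sum_{j<N}g_j$ satisfies $(\lambda-\A)g-f=-f_N+\sum_{j<N}(r_j-r_j')$. Therefore
$$\|(\lambda-\A)g-f\|_\infty\leq\big((CM/\lambda)^N+4L^{a_0N}K^{-d/2}\big)\|f\|_A.$$
Statements (1)--(3) follow for sufficiently large $a$.
\end{proof}

\subsection{Proof of uniqueness for periodic symbols}
We need one more observation. If a L\'evy exponent is large somewhere in a ball, then it is large on most of the ball.

\begin{lem}\label{l:count}
For $R,t\geq1$ we have
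$$\#\{u\in\Gamma:|u|\leq R,\ |\psi(u)|\leq t\}\leq CR^d\big(t/H(R)\big)^{1/2}.$$
\end{lem}
\begin{proof}
The function $\varrho:=|\psi|^{1/2}$ is continuous, even and subadditive. Let $S$ be the union of the unit cubes centred at the points to be counted. Then $\varrho\leq\tau:=C\sqrt t$ on $S$. Put $\varrho^*:=\max_{|v|\leq R}\varrho(v)$. By the intermediate value theorem there are points $v_j$ with $|v_j|\leq R$ and $\varrho(v_j)=3j\tau$ for all integers $0\leq j\leq\varrho^*/(3\tau)$.

On $v_j+S$ we have $|\varrho-3j\tau|\leq\tau$, so these sets are disjoint. They lie in a ball of radius $2R+\sqrt d$, and their number is at least
$$\max\{1,\varrho^*/(3\tau)\}\geq C^{-1}(H(R)/t)^{1/2}.$$
Comparing volumes proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:periodic}]
Let $X,Y$ be solutions with the same initial law, and let
$$\Delta(t):=Ee_{u_0}(X(t))-Ee_{u_0}(Y(t)).$$
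This function is bounded and continuous. Since $u_0$ is arbitrary, Proposition \ref{p:known}(2) reduces the claim to $\Delta=0$. For $g\in\T$ and $\mu>0$ the martingale property gives
$$E\int_0^\infty e^{-\mu t}(\mu-\A)g(X(t))dt=Eg(X(0)),$$
and likewise for $Y$. Hence
\begin{equation}\label{e:laplace}
\bigg|\int_0^\infty e^{-\mu t}\Delta(t)dt\bigg|\leq\frac2\mu\inf_{g\in\T}\|(\mu-\A)g-e_{u_0}\|_\infty.
\end{equation}

{\em Case 1: $H(R)\leq R^{1/7}$ for all large $R$.}
For large $n\in\N$ apply Proposition \ref{p:res} with
$$f=e_{u_0},\qquad\lambda=n,\qquad K=e^{n^2},\qquad N=\lceil n^{3/2}\rceil.$$
This is admissible because $aH(L^3)/\lambda\leq an^{-1/7}\leq1/e$. The error in (3) is at most
$$\exp\big(2aN\log n-n^2d/2\big)+e^{-N}\leq2\exp(-n^{3/2}).$$
By \eqref{e:laplace}, the sequence
$$\int_0^Te^{nt}\Delta(T-t)dt=e^{nT}\int_0^Te^{-nt}\Delta(t)dt,\quad n\in\N,$$
is bounded for any $T>0$. A continuous function $h$ on $[0,T]$ with $\sup_n|\int_0^Te^{nt}h(t)dt|<\infty$ vanishes identically, cf.\ \cite[Chapter 4, Lemma 1.1]{pazy}. Thus $\Delta=0$.

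{\em Case 2: $H(K)>K^{1/7}$ for arbitrarily large $K$.}
Fix $\mu>0$ and let $K$ tend to infinity through such values. Put
$$\eps:=\frac1{200d},\qquad\lambda:=K^\eps,\qquad N:=200d^2,\qquad W:=2L^{aN},\qquad n:=\lceil\lambda^2\rceil.$$
Note that $W$ grows only like a power of $\log K$. Since $H(L^3)\leq CL^6$ and $\lambda^N=K^d$, Proposition \ref{p:res} applies for large $K$, and $(aH(L^3)/\lambda)^N\leq K^{-d/2}$.

Starting from $f_0:=e_{u_0}$, we define $g_j,f_{j+1}\in\T$ and $r_j$ recursively. Let $g_j$ be the function which Proposition \ref{p:res} assigns to $f_j$, and set
$$r_j:=(\lambda-\A)g_j-f_j,\qquad f_{j+1}:=(\lambda-\mu)g_j.$$
Then
\begin{equation}\label{e:case2}
\|g_j\|_w\leq W\|f_j\|_A,\qquad\|r_j\|_\infty\leq WK^{-d/2}\|f_j\|_A,
\end{equation}
and $\deg f_j\leq|u_0|+nKW\leq R:=K^{1+3\eps}$ for $j\leq n$. By Lemma \ref{l:max},
\begin{equation}\label{e:contract}
\|f_{j+1}\|_\infty\leq(1-\mu/\lambda)\big(\|f_j\|_\infty+\|r_j\|_\infty\big).
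\end{equation}

We claim that $\|f_j\|_A\leq Q:=K^{d/2-3\eps}$ for all $j\leq n$ if $K$ is large. This is clear for $j=0$. Suppose that it holds up to some $j<n$. Then $\|r_i\|_\infty\leq WK^{-3\eps}$ for $i\leq j$, and \eqref{e:contract} gives
\begin{equation}\label{e:sup}
\|f_{j+1}\|_\infty\leq(1-\mu/\lambda)^{j+1}+nWK^{-3\eps}\leq2.
\end{equation}
We split the frequencies of $f_{j+1}$ according to the size of $\psi$. By \eqref{e:case2},
$$\sum_{|\psi(u)|>K^{2\eps}}|f_{j+1}[u]|\leq\lambda K^{-2\eps}\|g_j\|_w\leq K^{-\eps}WQ\leq Q/2.$$
We have $H(R)\geq H(K)>K^{1/7}$. By Lemma \ref{l:count}, the number of the remaining frequencies is at most
$$CK^{d+3d\eps+\eps-1/14}\leq CK^{d-7\eps},$$
because $(3d+8)\eps\leq11/200<1/14$. The Cauchy--Schwarz inequality, Parseval's identity and \eqref{e:sup} yield
$$\sum_{|\psi(u)|\leq K^{2\eps}}|f_{j+1}[u]|\leq CK^{d/2-7\eps/2}\|f_{j+1}\|_\infty\leq Q/2.$$
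This proves the claim.

Finally, $(\mu-\A)g_j=f_j-f_{j+1}+r_j$. The function $g:=\sum_{j<n}g_j$ therefore satisfies
$$\|(\mu-\A)g-e_{u_0}\|_\infty\leq\|f_n\|_\infty+\sum_{j<n}\|r_j\|_\infty\leq(1-\mu/\lambda)^n+2nWK^{-3\eps}.$$
The right-hand side tends to $0$ as $K\to\infty$. By \eqref{e:laplace} the Laplace transform of $\Delta$ vanishes at every $\mu>0$, whence $\Delta=0$.
\end{proof}

\appendix
\section{Trigonometric approximation}
The following lemma is the classical argument behind Bernstein's theorem, with the logarithmic loss at the endpoint made explicit. As before, $\|\cdot\|_A$ denotes the sum of the moduli of the coefficients.

\begin{lem}\label{l:bernstein}
For $K\geq2$ there is a linear map $S_K$ from continuous $2\pi\Z^d$-periodic functions to linear combinations of $e_k$, $k\in\Z^d$, $|k|\leq K$, such that
\begin{gather*}
\|f-S_Kf\|_\infty\leq CK^{-d/2}\|f\|_{C^{d/2}},\\
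\|S_Kf\|_A\leq C\log K\,\|f\|_{C^{d/2}},\qquad\|S_Kf\|_A\leq C\|f\|_{C^{d/2+1}}.
\end{gather*}
The constant depends only on $d$.
\end{lem}
\begin{proof}
Let $\zeta$ be smooth, supported in the unit ball and equal to $1$ near $0$. For $R>0$ set $S_Rf(x):=\int\check\zeta(y)f(x+y/R)dy$. This multiplies the $k$-th Fourier coefficient by $\zeta(k/R)$. The function $\check\zeta$ has integral one, and all its moments of positive order vanish. Taylor's formula gives
$$\|f-S_Rf\|_\infty\leq CR^{-\sigma}\|f\|_{C^\sigma},\quad\sigma\in\{d/2,\ d/2+1\}.$$
For $R\geq1$, the Cauchy--Schwarz inequality and Parseval's identity imply
$$\|S_Rf-S_{R/2}f\|_A\leq CR^{d/2}\|S_Rf-S_{R/2}f\|_\infty\leq CR^{d/2-\sigma}\|f\|_{C^\sigma}.$$
Sum over $R=K,K/2,K/4,\dots$ as long as $R\geq1$, and note that $\|S_Rf\|_A\leq\|f\|_\infty$ for $R<1$.
\end{proof}

\end{document}
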